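\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}

\title[Gonality over Finite Fields]{Weights and the Gonality of a Curve over a Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

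\begin{document}
\begin{abstract}
Faber, Grantham, and Howe proved that a curve of genus $g\ge5$ over $\FF_q$ has gonality at most $g$. We show that the gonality is at most $(5/6+4/\log_2q)g+3$, for every curve and in every characteristic. For curves satisfying the Petri condition, the leading constant $5/6$ can be replaced by the optimal value $1/2$. The main tool is a lower bound, obtained from the Fourier transform, for the Frobenius weights on the variety of factorizations of canonical divisors. Over an arbitrary fixed finite field, we also save a positive proportion of the genus in every asymptotically good family.
\end{abstract}
\maketitle

\section{Introduction}

All curves in this paper are smooth, projective, and geometrically connected. The \emph{gonality} $\gon(C)$ of a curve $C$ over a field $k$ is the least degree of a nonconstant function in $k(C)$. If $k$ is algebraically closed and $C$ has genus $g$, then $\gon(C)\le\lfloor(g+3)/2\rfloor$ by the existence theorem of Brill--Noether theory \cite{KL}, and equality holds for a general curve.

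Over a finite field, none of the pencils supplied by that theorem need be rational. A theorem of F.\,K.~Schmidt gives $\gon(C)\le g+1$. Faber, Grantham, and Howe \cite{FGH} classified the cases of equality, and showed that $\gon(C)\le g$ when $g\ge5$. We know of no better general bound in the literature. Khuri-Makdisi \cite{KM} bounds the number of rational special divisor classes from above, and Derickx and Terao \cite{DT} give algorithms that compute the gonality of a given curve. Our main result is the following.

\begin{theorem}\label{thm:main}
Every curve $C$ of genus $g$ over $\FF_q$ satisfies
\[
\gon(C)\le\left(\frac56+\frac{4}{\log_2q}\right)g+3.
\]
\end{theorem}

This saves a positive proportion of the genus over each fixed field with more than $2^{24}$ elements. Since the gonality is an integer, we can also drop the term involving $q$ when $q$ is large:

\begin{corollary}
If $q>2^{24g}$, then every curve of genus $g$ over $\FF_q$ has gonality at most $5g/6+3$.\qed
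\end{corollary}

The Brill--Noether bound suggests that more is true.

\begin{question}\label{q}
Is $\gon(C)\le(1/2+o(1))g$ as $g\to\infty$, for all curves over all finite fields?
\end{question}

We do not settle this question, but we prove two more results in its direction. The first shows that, over large fields, the only obstacle comes from canonical divisors that contain twice a moving divisor.

\begin{theorem}\label{thm:petri}
Let $C$ be a curve of genus $g$ over $\FF_q$. Let $\tau$ be the dimension of the set of canonical divisors on $C_{\Fbar}$ of the form $2G+E$ with $G,E\ge0$ and $\dim|G|\ge1$, and put $\tau=0$ if there are none. Then
\[
\gon(C)\le\left(\frac12+\frac4{\log_2q}\right)g+\frac\tau2+5.
\]
\end{theorem}

If all of the Petri maps $H^0(L)\otimes H^0(K-L)\to H^0(K)$ of $C_{\Fbar}$ are injective, then there are no such divisors, and $\tau=0$. Such a curve has geometric gonality $\lfloor(g+3)/2\rfloor$, so the constant $1/2$ cannot be lowered.

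The second result is elementary, and it applies over every finite field.

\begin{theorem}\label{thm:good}
Fix $q$. Consider a sequence of curves $C_{/\FF_q}$ with genus $g\to\infty$ such that, for each $m$, the number of closed points of degree $m$ is $(\phi_m+o(1))g$. Then
\[
\limsup\frac{\gon(C)}{g}\le1-\sum_{m\ge1}\phi_m\log_q(1+q^{-m}).
\]
\end{theorem}

Let us outline the proof of Theorem~\ref{thm:main}. As in \cite{FGH}, we begin with the duality between $D$ and $K-D$. Suppose that $\gon(C)>d$, and let $Y_d$ be the variety of pairs $(D,D')$ of effective divisors with $\deg D=d$ and $D+D'$ canonical.
\begin{enumerate}
\item Count the rational points of $Y_d$ exactly by Riemann--Roch. All of them are smooth points.
\item Compute the cohomology of $Y_d$ in low degrees. It predicts a slightly different count.
\item Show that the part of the constant sheaf of $Y_d$ with very low weight has small support. That support has no rational point, so this part can be discarded.
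\item Bound the Betti numbers of what remains. If $d$ is too large, the remaining cohomology cannot account for the discrepancy between (1) and (2).
\end{enumerate}
Section~\ref{sec:special} collects the facts about special divisors that we need. The first two steps occupy Section~\ref{sec:Y}. The third step, which is the heart of the argument, is in Section~\ref{sec:weights}, and the fourth is in Sections~\ref{sec:betti} and~\ref{sec:proof}. Section~\ref{sec:good} proves Theorem~\ref{thm:good} and is independent of the others.

\begin{remark}
Several of these steps have well-known models. The estimate of Hooley and Katz \cite{Hooley} counts points on a complete intersection in terms of the dimension of its singular locus, and Sawin \cite{Sawin} applied estimates of this kind to varieties of factorizations of polynomials. Theorem~\ref{thm:petri} follows that pattern. Step (3) is needed because the singular locus of $Y_d$ can have small codimension. Step (2) is a Lefschetz theorem in the spirit of Fulton and Lazarsfeld \cite{FL}. Proving divisibility with additive characters is the method of Ax and Katz, and Wan and Zhang \cite{WZ} bound Betti numbers by degenerating perverse sheaves.
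\end{remark}

We end the introduction with notation. We write $K$ for a canonical divisor, $C_d$ for the $d$th symmetric power of $C$, and $W^r_d\subset\Pic^d$ for the locus of classes $M$ with $\dim|M|\ge r$. We put
\[
N=g-1=\dim|K|.
\]
Sheaves have coefficients in $\Ql$ with $\ell\nmid q$, and cohomology is taken over $\Fbar$. We use the theory of weights and of perverse sheaves from \cite{Weil2,BBD}. By \emph{Artin vanishing} we mean that a perverse sheaf on an affine variety has $H^i=0$ for $i>0$ and $H^i_c=0$ for $i<0$, together with the relative form of this statement \cite[\S4.1]{BBD}.

\section{Implications of Castelnuovo's Inequalities}\label{sec:special}

Our aim here is to sharpen the theorems of Clifford and Martens for curves of large gonality. Statements of this type are classical in characteristic zero; compare \cite[Lemme~5.1]{Beauville} and \cite{CM}. We give proofs that work in every characteristic. Assume that $g\ge6$.

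Call a morphism $C_{\Fbar}\to C'$ a \emph{small cover} if it has degree $n\in\{2,3\}$ and the genus $g'$ of the curve $C'$ satisfies $2ng'+(n-1)^2<g$.

\begin{lemma}\label{lem:cover}
If $C_{/\FF_q}$ admits a small cover, then $\gon(C)\le g/2+1$.
\end{lemma}

\begin{proof}
Two distinct subfields of $\Fbar(C)$ of prime index $n$ generate the whole field. If both have genus $g'$, the Castelnuovo--Severi inequality \cite[Thm.~3.11.3]{St} gives $g\le2ng'+(n-1)^2$. Hence $\Fbar(C')$ equals each of its Galois conjugates, and the cover descends to $\FF_q$. Schmidt's bound gives $\gon(C)\le n(g'+1)\le g/2+1$.
\end{proof}

For the rest of the section we work over an algebraically closed field. At a class $M$ with $\dim|M|=r$, the tangent space of $W^r_\delta$ is the annihilator of the image of
\[
\mu_M\colon H^0(M)\otimes H^0(K-M)\to H^0(K)
\]
\cite[IV.4]{ACGH}. If $\delta\le g-1$, then both factors are nonzero, and the image has dimension at least $h^0(M)+h^1(M)-1$. This gives the inequality of Martens \cite{Martens}:
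\begin{equation}\label{eq:martens}
\dim W^r_\delta\le\delta-2r\qquad(\delta\le g-1).
\end{equation}
Here and below, the empty set has dimension $-\infty$.

Suppose that $|M|$ is basepoint free, of degree $\delta$ and dimension $r\ge2$, and maps $C$ birationally onto its image. Let $F$ be the function field of $|M|$. The generic member $\Gamma$ of $|M|$ is the spectrum of a separable extension $E/F$ of degree $\delta$. Its Galois group is doubly transitive, because the triples consisting of two general points of $C$ and a hyperplane through their images form an irreducible variety. So $E/F$ has no proper intermediate field. The analogue of Kneser's theorem due to Hou, Leung, and Xiang \cite{HLX} then says that nonzero $F$-subspaces $A,B\subset E$ satisfy
\begin{equation}\label{eq:kneser}
\dim AB\ge\min(\delta,\ \dim A+\dim B-1).
\end{equation}
Take $A$ to be the image of $H^0(M)\otimes F$ in $E$, after trivializing $M$ on $\Gamma$. It has dimension $r$, so $h^0(jM)-h^0((j-1)M)\ge\dim A^j\ge\min(\delta,j(r-1)+1)$. Summing over $j$ gives Castelnuovo's bound
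\begin{equation}\label{eq:cast}
g\le\sum_{j\ge1}\max\bigl(0,\ \delta-1-j(r-1)\bigr).
\end{equation}

\begin{proposition}\label{prop:cliff}
Suppose that $C$ has no small cover. If $\deg M=\delta\le g-1$ and $\dim|M|=r\ge0$, then
\[
\delta-2r\ge\min(2r-2,\ g/3-1).
\]
\end{proposition}

\begin{proof}
We may assume that $r\ge2$, that $|M|$ is basepoint free, and that $\delta\le4r-3$. Let $\pi\colon C\to C'$ be the map to the normalization of the image of $C$ under $|M|$, let $n=\deg\pi$, and let $g'$ be the genus of $C'$. Then $M=\pi^*M'$ with $\dim|M'|=r$. Since $\delta\ge nr$, we have $n\le3$.

If $n=2$ or $3$, then $\deg M'<2r$, so $M'$ is nonspecial by Clifford's theorem. Thus $\delta=n(r+g')$, and $\delta-2r\ge ng'\ge(g-4)/2\ge g/3-1$.

If $n=1$, then \eqref{eq:cast} has at most three nonzero terms. It has at least two, because $\delta<g$. With three terms it reads $g\le3(\delta-2r)+3$. With two it reads $g\le\frac32(\delta-2r)+\frac12\delta+1$, and so $\delta-2r\ge(g-1)/3$.
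\end{proof}

\begin{proposition}\label{prop:martens}
Suppose that $C$ has no small cover. Then $\dim W^r_\delta\le\delta-3r+1$ for $r\ge0$ and $\delta\le g-1$.
\end{proposition}

\begin{proof}
By \eqref{eq:martens} we may assume that $r\ge2$. Let $Z$ be a component of $W^r_\delta$, let $\Omega$ be an algebraic closure of $\Fbar(Z)$, and let $M\in Z(\Omega)$ be the generic point. We may assume that $\dim|M|=r$. If $|M|$ has a base point, then $Z\subset W^r_{\delta-1}+C$, and we use induction on $\delta$. Otherwise define $\pi$, $n$, $M'$, $g'$ over $\Omega$ as in the last proof.

Suppose that $n=1$. Some member of $|M|$ passes through $r$ general points, and $h^0(K-M)>r$, so $h^0(K-2M)\le h^0(K-M)-r$. Hence $H^0(K-M)$ restricts on $\Gamma$ to a space of dimension at least $r$. By \eqref{eq:kneser} and Clifford's theorem, the image of $\mu_M$ restricts on $\Gamma$ to a space of dimension at least $2r-1$. The kernel of this restriction contains a copy of $H^0(K-M)$. So $\mu_M$ has rank at least $(g-\delta+r)+(2r-1)$, as required.

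Suppose that $n=2$. Then $\pi$ is either the quotient by an involution or the Frobenius map, so it is defined over $\Fbar$. We have $\deg M'\ge2r$. For special $M'$ this is Clifford's theorem. For nonspecial $M'$ it follows from $2(r+g')=\delta\le g-1\le4g'$. Therefore $\dim Z\le\dim W^r_{\delta/2}(C')\le\delta/2-r\le\delta-3r$.

Suppose that $n\ge3$. For general $x_1,\dots,x_{r-1}\in C(\Fbar)$, the class $M_1=M-\sum\pi^*\pi(x_i)$ has $\dim|M_1|=1$. By \eqref{eq:martens} it is defined over an algebraically closed field $\Omega_0\subset\Omega$ of transcendence degree at most $\delta-n(r-1)-2\le\delta-3r+1$. Let $f\in\Omega_0(C)$ be the ratio of two independent sections of $M_1$. Then $\Omega(f)\subset\Omega(C')\subset\Omega(C)$. The extension $\Omega_0(C)/\Omega_0(f)$ has a primitive element, and $\Omega(C')$ is generated over $\Omega(f)$ by the coefficients of a monic factor of its minimal polynomial. These coefficients lie in $\Omega_0(C)$, which is algebraically closed in $\Omega(C)$. So $\pi$ is defined over $\Omega_0$, and hence so is $M$. This bounds $\dim Z$.
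\end{proof}

\section{Factorizations of Canonical Divisors}\label{sec:Y}

For $0\le d\le g-1$, let
\[
Y_d=\{(D,D')\in C_d\times C_{2g-2-d}: D+D'\in|K|\}.
\]
Addition of divisors is finite and flat. So $Y_d$ is finite over $|K|$ and is a local complete intersection of pure dimension $N$. In particular, $\Ql[N]$ is a perverse sheaf on $Y_d$ \cite[III.6.5]{KW}.

Let $D,D'$ be any effective divisors, with $D+D'\in|M|$ and $G=\gcd(D,D')$. The tangent space to the symmetric power at $D+D'$ is $H^0(M|_{D+D'})$, and the differential of addition has cokernel $H^0(M|_G)$. Let $\Lambda=\PP(V)\subset|M|$ be a linear system through $D+D'$. Then
\begin{equation}\label{eq:smooth}
\text{the preimage of $\Lambda$ is smooth at $(D,D')$}\iff V\to H^0(M|_G)\text{ is onto.}
\end{equation}
For $\Lambda=|K|$, this says that $Y_d$ is smooth at $(D,D')$ exactly when $\dim|G|=0$.

Write $A_d=\#C_d(\FF_q)$.

\begin{lemma}\label{lem:count}
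If $\gon(C)>d$, then $Y_d$ is smooth at each of its rational points, and
\[
\#Y_d(\FF_q)=A_d\,\frac{q^{g-d}-1}{q-1}.
\]
\end{lemma}

\begin{proof}
No rational effective divisor of degree at most $d$ moves. Applied to $G$, this gives smoothness. Applied to $D$, it gives $h^0(K-D)=g-d$.
\end{proof}

Let $T$ be a closed point of degree $2g$, and put
\[
Y'=\{(D,D'')\in C_d\times C_{4g-2-d}:D+D''\in|K+T|\}.
\]
This is a projective bundle over $C_d$ of total dimension $3g-2$. We identify $Y_d$ with the locus $D''\ge T$.

\begin{lemma}\label{lem:lefschetz}
The restriction map $H^i(Y')\to H^i(Y_d)$ is an isomorphism for $i\le N-2$.
\end{lemma}

\begin{proof}
The map $C_d\to\Pic^d$ is semismall by \eqref{eq:martens}. The projection $\varphi\colon Y'\to C_{4g-2-d}$ is its base change along the smooth map $D''\mapsto K+T-D''$. Hence $R\varphi_*\Ql[3g-2]$ is perverse. The locus $D''\not\ge T$ is the union of the $2g$ open sets $x\notin D''$, for $x\in T(\Fbar)$. These are complements of ample divisors, so they and their intersections are affine. Artin vanishing and the Mayer--Vietoris spectral sequence give $H^i_c(Y'\setminus Y_d)=0$ for $i<(3g-2)-(2g-1)=N$.
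\end{proof}

\section{Implications of the Fourier Transform}\label{sec:weights}

The perverse sheaf $\Ql[N]$ on $Y_d$ is mixed of weights at most $N$. Let $\cG_{d,w}$ be the graded piece of weight $N-w$ in its weight filtration \cite[5.3.5]{BBD}. For $w\ge1$ it is supported on the singular locus. The goal of this section is the following bound.

\begin{theorem}\label{thm:support}
Suppose that $g\ge6$ and that $C$ has no small cover. If $d\le g-1$ and $w\ge(g+3)/6$, then the support of $\cG_{d,w}$ has dimension at most $(g-1)/2$.
\end{theorem}

We may replace $\FF_q$ by a finite extension whenever we wish. Call a complex \emph{$\lambda$-divisible} if, at every closed point $x$, each eigenvalue of geometric Frobenius on the stalk is $(\#\kappa(x))^\lambda$ times an algebraic integer. This property is preserved by $Rf_!$ \cite[5.2.2]{SGA7}. It is also preserved by $Rf_*$. This is \cite[5.6]{SGA7}, where resolution of singularities can be replaced by alterations; see \cite{Zheng}.

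\begin{lemma}\label{lem:div}
If a complex is $\lambda$-divisible, then so is every simple constituent of its perverse cohomology sheaves.
\end{lemma}

\begin{proof}
We use induction on the dimension $n$ of the support of the complex $\cA$. Let $j$ be the inclusion of a smooth affine open subset of the support, of pure dimension $n$ and with complement of smaller dimension, on which $\cA$ has lisse cohomology sheaves. The inductive hypothesis applies to the restriction of $\cA$ to the complement. So it suffices to treat $j_!\cL[n]$, where $\cL$ is lisse, simple, and $\lambda$-divisible. The cone of $j_!\cL[n]\to Rj_*\cL[n]$ is $\lambda$-divisible and has smaller support. Hence the kernel of this map has $\lambda$-divisible constituents. The only other constituent is the image, which is then $\lambda$-divisible too.
\end{proof}

Next we remove the points of $D$ that play no part in the singularity.

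\begin{lemma}\label{lem:local}
Let $S$ be an irreducible component of the support of $\cG_{d,w}$. For some $e\le d$, the support of $\cG_{e,w}$ has an irreducible component $S'$ with $\dim S'=\dim S$, all of whose points $(G,G')$ satisfy $G\le G'$.
\end{lemma}

\begin{proof}
Let $(D,D')$ be a general point of $S$, and let $e=\deg\gcd(D,D')$. Write $D=D_1+D_2$ and $D'=D_1'+D_2'$, where $D_1,D_1'$ are supported at the points at which the multiplicity of $D$ is at most that of $D'$, and $D_2,D_2'$ are supported at the other points. Then $\gcd(D,D')=D_1+D_2'$.

Let $X$ be the scheme of quadruples of effective divisors of these four degrees, with canonical sum, such that $D_1+D_1'$ is disjoint from $D_2+D_2'$. Addition of disjoint divisors is \'etale. So we have \'etale maps $X\to Y_d$ and $X\to Y_e$, given by $(D_1+D_2,D_1'+D_2')$ and $(D_1+D_2',D_1'+D_2)$. The two pairs always have the same greatest common divisor. The weight filtration commutes with \'etale pullback, so $\cG_{d,w}$ and $\cG_{e,w}$ have the same pullback to $X$. Take a component of the preimage of $S$, and let $S'$ be the closure of its image in $Y_e$. At a general point $(G,G')$ of $S'$ we have $\deg\gcd(G,G')=e$. This means that $G\le G'$, which is a closed condition.
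\end{proof}

\begin{proposition}\label{prop:fourier}
Let $S'$ be a component of the support of $\cG_{e,w}$, of dimension $s$. Let $\sigma$ be the dimension of the general fiber of $S'$ over its image in $C_e$. Then
\[
w+s\le2e+2\sigma-N.
\]
\end{proposition}

\begin{proof}
Put $\cG=\cG_{e,w}$, and let $y=(G,G')$ be a general point of $S'$, which we may assume is rational. Near $y$, the sheaf $\cG$ is a lisse sheaf on $S'$ placed in degree $-s$. So the stalk $\cG_y$ is nonzero and has weight $N-w-s$.

Embed $Y_e$ in $C_e\times|K|$. Let $V\cong\mathbb{A}^N$ be an affine chart of $|K|$ with origin $G+G'$. For a complex $\cA$ on $C_e\times V$, let $\widehat\cA$ be its Fourier--Deligne transform relative to $C_e$. Its stalk at $(B,\xi)\in C_e\times V^\vee$ is
\[
R\Gamma_c\bigl(\{B\}\times V,\ \cA\otimes\cL_\psi(\xi)\bigr)[N],
\]
where $\cL_\psi$ is an Artin--Schreier sheaf. This transform is exact on perverse sheaves \cite[1.3.2.3]{Laumon}.

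The fiber of $Y_e$ over $B$ is $|K-B|$, so its intersection with $V$ is empty or is an affine space of dimension at least $N-e$. The compactly supported cohomology of $\cL_\psi(\xi)$ on an affine space of dimension $a$ is zero, or is a line on which Frobenius acts by $q^a$ times a root of unity. So the transform of the constant sheaf of $Y_e$ is $(N-e)$-divisible. By exactness and Lemma~\ref{lem:div}, so is $\widehat\cG$.

Now restrict to the fiber over $G$. There the support of $\cG$ has dimension $\sigma$ at the origin. Choose a linear subspace $U\subset V$ of codimension $\sigma$ such that the origin is an isolated point of its intersection with the support. Then $\cG_y$ is a direct summand of $R\Gamma_c(U,\cG)$. By orthogonality of characters, up to a shift we have
\[
R\Gamma_c(U,\cG)(-\sigma)\cong R\Gamma_c(U^\perp,\widehat\cG).
\]
The right side is $(N-e)$-divisible, so $\cG_y$ is $(N-e-\sigma)$-divisible. A Weil number that is an algebraic integer has nonnegative weight. Therefore $N-w-s\ge2(N-e-\sigma)$.
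\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Take $S'$ as in Lemma~\ref{lem:local}, and $s,\sigma$ as in Proposition~\ref{prop:fourier}. For a general point $(G,G')$ of $S'$, put
\[
r=\dim|G|,\qquad\alpha=\dim|2G|,\qquad\beta=\dim|K-2G|.
\]
Riemann--Roch gives $\alpha=2e-N+\beta$. The fiber of $S'$ over $G$ lies in $|K-2G|$, so $0\le\sigma\le\beta$. Since also $\sigma\le s$, Proposition~\ref{prop:fourier} yields
\begin{equation}\label{eq:ab}
w\le\alpha\qquad\text{and}\qquad w+s\le\alpha+\beta=2(e+\beta)-N.
\end{equation}

Suppose first that $\beta\ge(g+3)/6$. Both $2G$ and $K-2G$ have Clifford index $N-\alpha-\beta$, and one of them has degree at most $g-1$. Proposition~\ref{prop:cliff} gives $N-\alpha-\beta\ge g/3-1$. Hence $s\le2g/3-w\le(g-1)/2$.

Now suppose that $\beta<(g+3)/6$. Then $\beta<\alpha$, so $\deg(K-2G)<g-1$. Let $m$ be the dimension of the family of classes of the divisors $G$, so that $s\le\beta+r+m$. Doubling is a finite map on the Picard scheme, so the classes $K-2G$ also form a family of dimension $m$. Proposition~\ref{prop:martens} gives
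\[
m\le e-3r+1\qquad\text{and}\qquad m\le2N-2e-3\beta+1.
\]
Adding the first inequality to twice the second, we obtain $3s\le4N+3-3(e+\beta)$. By \eqref{eq:ab}, it follows that $9s\le5N+6-3w\le(9g-1)/2$. Thus $s<g/2$.
\end{proof}

\section{Betti Numbers}\label{sec:betti}

In this section we work over $\Fbar$.

\begin{proposition}\label{prop:betti}
Let $g/2\le d\le g-1$. Every perverse quotient $\cQ$ of $\Ql[N]$ on $Y_d$ satisfies $\sum_ih^i(Y_d,\cQ)\le4g^3\,14^g$.
\end{proposition}

We compare $Y_d$ with a family of varieties whose general member is smooth. Put $d'=2g-1-d$, and let $\pi\colon C_d\times C_{d'}\to C_{2g-1}$ be addition. The target is a $\PP^N$-bundle over $\Pic^{2g-1}$. For a linear subspace $\Lambda$ of dimension $j$ in a fiber $|M|$, the scheme $Z_\Lambda=\pi^{-1}(\Lambda)$ is a local complete intersection of pure dimension $j$.

\begin{lemma}
If $M$ and $\Lambda\subset|M|$ are general, then $Z_\Lambda$ is smooth.
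\end{lemma}

\begin{proof}
By \eqref{eq:smooth}, a singular point gives a divisor $2G+E\in\Lambda$ with $e=\deg G\ge1$, and a nonzero linear form $u$ on $H^0(M|_G)$ that kills the sections in $\Lambda$.

If $u$ kills all of $H^0(M)$, then $h^1(G+E)>0$, so $G+E$ is contained in a canonical divisor. Such pairs $(G,E)$ form a family of dimension at most $g-1$, and so they do not occur for general $M$.

Otherwise $u$ defines a hyperplane of $|M|$. The triples $(G,E,[u])$ form a family of dimension $e+(2g-1-2e)+(e-1)=g+N-1$. The subspaces that contain a given point and lie in a given hyperplane through it have codimension at least $N$ in the Grassmannian. So the bad $\Lambda$ do not fill the Grassmann bundle over $\Pic^{2g-1}$.
\end{proof}

\begin{lemma}\label{lem:affine}
For every $\Lambda$ of dimension $j$ and every hyperplane $H\subset\Lambda$, we have $h^j_c(Z_\Lambda\setminus Z_H)\le g\,14^g$.
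\end{lemma}

\begin{proof}
Suppose first that $M$, $\Lambda$, and $H$ are general, and put $\epsilon_j=\chi(Z_\Lambda)-\chi(Z_H)$. We use the standard classes $x$ and $\theta$ on $C_d$. The total Chern class of $C_d$ is $(1+x)^{d-g+1}e^{-\theta/(1+x)}$, and the pushforward of $x^a$ to $\Pic^d$ is $\theta^{g-d+a}/(g-d+a)!$, read as zero if the exponent is negative \cite{Mac,ACGH}. These formulas hold in every characteristic, since $C$ lifts to characteristic zero.

The variety $Z_{|M|}$ is a smooth fiber of $C_d\times C_{d'}\to\Pic^{2g-1}$. On it, the two classes $\theta$ agree, and the hyperplane class of $|M|$ is $h=x_1+x_2$. The pushforward formula gives
\[
\int_{Z_{|M|}}x_1^ax_2^b\,\frac{\theta^k}{k!}=\frac{g!}{(g-d+a)!\,(g-d'+b)!\,k!}\qquad(a+b+k=N).
\]
By adjunction, $\epsilon_j$ is the integral over $Z_{|M|}$ of $c(C_d)c(C_{d'})h^{N-j}/(1+h)^{N-j+1}$. Put $t=g-d$. By the multinomial theorem, $\epsilon_j$ is the constant term of the Laurent series
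\[
x_1^tx_2^{1-t}(1+x_1)^{1-t}(1+x_2)^t
\left(\frac1{x_1(1+x_1)}+\frac1{x_2(1+x_2)}\right)^{g}
\frac{h^{N-j}}{(1+h)^{N-j+1}}.
\]
We estimate it on the torus $|x_1|=|x_2|=1/4$. Since $1\le t\le g/2$, we get
\[
|\epsilon_j|\le\tfrac12(5/3)^t(32/3)^g\le\tfrac12\,14^g.
\]

Let $m_j$ be the middle Betti number of a general $Z_\Lambda$, with $m_{-1}=0$. Poincar\'e duality and the weak Lefschetz theorem give $(-1)^j\epsilon_j=m_j-2h^{j-1}(Z_\Lambda)+m_{j-1}$ and $h^{j-1}(Z_\Lambda)\le m_{j-1}$. So $m_j\le|\epsilon_j|+m_{j-1}$, and $m_j\le\frac12g\,14^g$ for all $j$. The required bound follows from $h^j_c(Z_\Lambda\setminus Z_H)\le m_j+m_{j-1}$.

It remains to specialize. Let $B$ be the smooth irreducible variety of flags $H\subset\Lambda$, and let $f\colon X\to B$ be the family of the varieties $Z_\Lambda\setminus Z_H$. The morphism $f$ is affine, and $X$ is smooth because it is smooth over $C_d\times C_{d'}$. By Artin vanishing, $Rf_!\Ql[j+\dim B]$ lies in nonnegative perverse degrees. Hence $R^jf_!\Ql$ has no nonzero local section with nowhere dense support. Each of its stalks therefore injects into the generic stalk.
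\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:betti}]
Choose a point $x_0$, and let $\Lambda_N=|K+x_0|$. The map $(D,D')\mapsto(D,D'+x_0)$ embeds $Y_d$ in $Z_{\Lambda_N}$. Both have pure dimension $N$, so restriction is a surjection between their perverse sheaves $\Ql[N]$. Thus $\pi_*\cQ$ is a quotient of $\cE=\pi_*\Ql[N]$ on $\Lambda_N$. Cohomology occurs only in the $2N+1<2g$ degrees from $-N$ to $N$. So it suffices to show that $h^i(\cG)\le g^2\,14^g$ for every perverse subsheaf $\cG\subset\cE$ and every $i$.

Choose a general flag $\Lambda_0\subset\dots\subset\Lambda_N$. Let $\cG_j$ and $\cE_j$ be the restrictions of $\cG$ and $\cE$ to $\Lambda_j$, shifted by $j-N$. By Deligne's generic base change theorem, applied to the universal hyperplane, $\cG_j$ is a perverse subsheaf of $\cE_j$, and the exceptional restriction of $\cG_j$ to $\Lambda_{j-1}$ is $\cG_{j-1}[-1]$. Artin vanishing on $\Lambda_j\setminus\Lambda_{j-1}$ gives
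\begin{gather*}
h^i(\cG_j)\le h^{i+1}(\cG_{j-1})\quad(i<0),\qquad
h^i(\cG_j)\le h^{i-1}(\cG_{j-1})\quad(i>0),\\
h^0(\cG_j)\le h^0_c(\Lambda_j\setminus\Lambda_{j-1},\cG_j)+h^1(\cG_{j-1}).
\end{gather*}
It also shows that $H^0_c$ of $\cG_j$ on this affine space injects into $H^0_c$ of $\cE_j$. The latter has dimension at most $g\,14^g$ by Lemma~\ref{lem:affine}. By induction, $h^i(\cG_j)\le(j+1)g\,14^g$.
\end{proof}

\section{Bounding the Gonality}\label{sec:proof}

We will use the following form of Weil's bound \cite[Cor.~5.2.10]{St}. The number $a_m$ of closed points of degree $m$ satisfies
\begin{equation}\label{eq:weil}
|ma_m-q^m|\le(2+7g)q^{m/2}.
\end{equation}

\begin{proposition}\label{prop:final}
Suppose that $g\ge5$, $q>2^8$, $g/2\le d\le g-1$, and $\gon(C)>d$. Let $w_0\ge1$ and $s_0\ge0$ be integers such that the support of $\cG_{d,w}$ has dimension at most $s_0$ for all $w\ge w_0$. Then
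\[
d\le\frac{g+1+w_0+s_0}2+\frac{4g+18}{\log_2q}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:weil}, the point $T$ used to define $Y'$ exists, and $A_d\ge a_d\ge q^d/(2g)$. Let $\mathcal W$ be the part of $\Ql[N]$ on $Y_d$ of weight at most $N-w_0$, and let $\cQ=\Ql[N]/\mathcal W$. By Lemma~\ref{lem:count}, $\cQ$ agrees with $\Ql[N]$ on a smooth neighborhood of each rational point. There its Verdier dual is $\Ql[N](N)$. Write $\Phi$ for geometric Frobenius. Duality and the trace formula give
\begin{align*}
\sum_i(-1)^i\Tr\bigl(\Phi^{-1}\mid H^{i-N}(Y_d,\cQ)\bigr)&=q^{-N}\#Y_d(\FF_q)=A_d\,\frac{q^{1-d}-q^{1-g}}{q-1},\\
\sum_i(-1)^i\Tr\bigl(\Phi^{-1}\mid H^i(Y')\bigr)&=q^{2-3g}\#Y'(\FF_q)=A_d\,\frac{q^{1-d}-q^{2-3g}}{q-1}.
\end{align*}
These two numbers differ by at least $A_dq^{-g}\ge q^{d-g}/(2g)$.

We now compare the sums term by term. The support of $\mathcal W$ has dimension at most $s_0$, so its cohomology vanishes in degrees below $-s_0$. Together with Lemma~\ref{lem:lefschetz}, this gives
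\[
H^{i-N}(Y_d,\cQ)\cong H^i(Y_d)\cong H^i(Y')\qquad(i\le N-s_0-2).
\]
These terms cancel. The sheaf $\cQ$ has weights at least $N-w_0+1$, and $Y_d$ is proper. So in the remaining degrees, all eigenvalues in both sums have weight at least $\nu=N-w_0-s_0$.

The Betti numbers of $C_d$ have sum at most $g\,4^g$ \cite{Mac}, so those of $Y'$ have sum at most $3g^2\,4^g$. By Proposition~\ref{prop:betti}, the two sums differ by at most $5g^3\,14^gq^{-\nu/2}$. Hence
\[
q^{d-g+\nu/2}\le10g^4\,14^g\le2^{18}\,16^g.
\]
Taking logarithms completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\gon(C)\le g+1$, we may assume that $g\ge13$ and $q>2^{24}$. We may also assume that $\gon(C)>g/2+1$. Then $C$ has no small cover, by Lemma~\ref{lem:cover}. Put $d=\gon(C)-1$, so that $g/2\le d\le g-1$ by \cite{FGH}. Theorem~\ref{thm:support} allows us to take $w_0=\lceil(g+3)/6\rceil\le(g+8)/6$ and $s_0=\lfloor(g-1)/2\rfloor$ in Proposition~\ref{prop:final}. We obtain
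\[
\gon(C)\le1+\frac{10g+11}{12}+\frac{4g}{\log_2q}+\frac34<\left(\frac56+\frac4{\log_2q}\right)g+3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:petri}]
In the same way, we may assume that $g\ge5$, that $q>2^8$, and that $d=\gon(C)-1$ lies between $g/2$ and $g-1$. By \eqref{eq:smooth}, the singular locus of $Y_d$ has dimension at most $\tau$. Apply Proposition~\ref{prop:final} with $w_0=1$ and $s_0=\tau$.
\end{proof}

\section{Curves with Many Points}\label{sec:good}

Here we apply the pigeonhole principle in the class group, to divisors that need not be effective.

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Let $h$ be the class number of $C$. Tsfasman \cite{Ts} proved that
\begin{equation}\label{eq:ts}
\sum_m\frac{m\phi_m}{q^{m/2}-1}\le1\qquad\text{and}\qquad
\frac{\log_qh}{g}\longrightarrow1-\sum_m\phi_m\log_q(1-q^{-m}).
\end{equation}
Put $\Sigma=\sum_m\phi_m\log_q(1+q^{-m})$. For $x=q^{-m}\le1/2$ we have
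\begin{equation}\label{eq:calc}
(x^{-1/2}-1)\frac{\log(1+x)}{\log(1/x)}\le\frac1{4\log2}<0.37
\qquad\text{and}\qquad
(x^{-1/2}-1)\frac{2x}{1-x^2}<0.6.
\end{equation}
In particular, $\Sigma<0.37$. Fix a small $\varepsilon>0$ and a large integer $m_0$, and let $d=\lceil(1-\Sigma+\varepsilon)g\rceil\ge0.63g$.

For a divisor $E=\sum n_PP$, write $\|E\|=\sum|n_P|\deg P$. Give the divisors supported at points of degree at most $m_0$ the probability distribution $q^{-\|E\|}/Z$, where
\[
Z=\prod_{m\le m_0}\left(\frac{1+q^{-m}}{1-q^{-m}}\right)^{a_m}.
\]
At a point of degree $m$, the mean of $|n_P|$ is $2x/(1-x^2)$. By \eqref{eq:ts} and \eqref{eq:calc}, the mean of $\|E\|$ is at most $(0.6+o(1))g$. So for large $g$, Markov's inequality shows that $\|E\|\le0.62g$ with probability at least $1/40$.

To each such $E$, add a closed point of degree $d-\|E\|\ge0.01g$. By \eqref{eq:weil}, there are at least $q^{d-\|E\|}/(2d)$ choices. We obtain at least $q^dZ/(80d)$ distinct divisors $E'$ with $\|E'\|=d$, and their degrees take at most $2d+1$ values. If $m_0$ is large in terms of $\varepsilon$, then \eqref{eq:ts} shows that $q^dZ/(80d)>(2d+1)h$ for large $g$. So two of these divisors are linearly equivalent. Their difference is the divisor of a nonconstant function with at most $2d$ zeros and poles in all. Hence $\gon(C)\le d$. Now let $\varepsilon\to0$.
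\end{proof}

\end{document}
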